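# Homotopy invariance of the motivic sphere at the residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burghardt proved that the sphere in the category $\mathrm{MS}_S$ of non-$\mathbb A^1$-invariant motivic spectra over a regular scheme $S$ becomes $\mathbb A^1$-invariant once all positive residue characteristics are inverted. For smooth schemes over Dedekind schemes, and for regular schemes over fields, we show that no odd prime has to be inverted. Modulo the Hopf map $\eta$, no prime has to be inverted. Consequently $\mathrm{MGL}$ is $\mathbb A^1$-invariant over these bases, and the Hopkins–Morel isomorphism holds before $\mathbb A^1$-localization.

## 1. Introduction

Annala, Hoyois and Iwasa ask whether the sphere $\mathbb S\in\mathrm{MS}_S$ is $\mathbb A^1$-invariant when $S$ is regular noetherian [AHI24, 1.6]; see also [Ho2].

**Previous results.** Hoyois [Ho1] identified $\mathbb S^+_{\mathbb Q}$ with rational motivic cohomology. Burghardt [Bu] proved that an integer acts invertibly on the reduced affine line exactly when it is invertible on $S$. He deduced that $\mathbb S[P^{-1}]$ is $\mathbb A^1$-invariant for regular $S$, where $P$ is the set of primes not invertible on $S$. This settles characteristic zero. Over $\mathbb Z$ it is a statement about the rational sphere only.

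Over a perfect field with resolution of singularities, Park [Pa] proved the analogous statement for the logarithmic sphere. Chen [Ch] embeds logarithmic motivic spectra in $\mathrm{MS}$, and the preprint [Log], which I could not consult, appears to identify the two categories. With the resolution of singularities announced in December 2026 [Ko], these results should settle the case of a base field. That route uses smooth compactifications, which are not available over $\mathbb Z$. We do not use it.

**New results.**

**Theorem A.** *Let $S$ be a scheme each of whose local rings is a filtered colimit of smooth algebras over a field or a discrete valuation ring. In $\mathrm{MS}_S$:*

1. *$\mathbb S/\eta$, and hence the $\eta$-completed sphere, is $\mathbb A^1$-invariant;*
2. *$\mathbb S[1/2]$ is $\mathbb A^1$-invariant;*
3. *$\mathbb S$ is $\mathbb A^1$-invariant if $2$ is invertible on $S$.*

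The hypothesis holds for smooth schemes over Dedekind schemes, with arbitrary ramification. By Popescu's theorem it also holds for regular schemes over a field and for unramified regular schemes. For example, over $\mathbb Z[1/2]$ the sphere itself is $\mathbb A^1$-invariant, whereas [Bu] inverts every odd prime. The main novelty is mixed characteristic. In characteristic $p$ the proof needs no resolution of singularities.

**Corollary B.** *For $S$ as in Theorem A, $\mathrm{MGL}\in\mathrm{MS}_S$ is $\mathbb A^1$-invariant, so it agrees integrally with Voevodsky's spectrum. For every derived scheme $f\colon T\to\operatorname{Spec}\mathbb Z$,*
$$\mathrm{MGL}/(a_1,a_2,\dots)\simeq f^*H\mathbb Z\quad\text{in }\mathrm{MS}_T,$$
*where the $a_j$ are polynomial generators of the Lazard ring.*

We do not treat general ramified regular schemes, or the $\eta$-periodic $2$-primary part at points of characteristic $2$.

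**Method.** We show that the failure of $\mathbb A^1$-invariance at $p$, modulo $\eta$, is detected by the Hodge homology of the special fibre (§§3–4). We then bound the Hodge homology of mod $p$ motivic cohomology using functor cohomology (§5). The bound is exactly the size of the dual Steenrod algebra computed by Bachmann and Hopkins [BH], so there is no room for an error term.

Section 3 follows ideas of [CTHK], [Mo] and [BM]. Lemma 5.4 is suggested by the description of Hodge cohomology in [MRT]. The cotangent complex used there also appears in [BH].

## 2. Preliminaries

Fix a prime $p$ and put $k=\mathbb F_p$. Let $\sigma$ be the symmetric monoidal functor from Nisnevich sheaves of spectra on $\mathrm{Sm}_S$ to $\mathrm{MS}_S$, with right adjoint $\omega$. Abelian sheaves are regarded as Eilenberg–Mac Lane sheaves. Put
$$\mathbb G=\Sigma^{-1}\mathbb P^1,\qquad E\{n\}=E\otimes\mathbb G^{\otimes n},\qquad E_n=\omega(E\{n\}),\qquad A=\Sigma^\infty(\mathbb A^1,0).$$
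We call the $E_n$ the *levels* of $E$. For a sheaf $G$, write $G^{\mathbb G}=\underline{\mathrm{Hom}}(\mathbb G,G)$.

Let $L$ be $\mathbb A^1$-localization. Call $E$ *invariant* if $E\simeq LE$, and *acyclic* if $LE=0$. The acyclic objects form the localizing ideal generated by $A$. Put
$$C_S=\operatorname{cofib}(\mathbb S\to L\mathbb S),\qquad M=\mathrm{MGL}/(p,a_1,a_2,\dots).$$

### Results used

**(I1)** [AI, AHI23, AHI24]. For qcqs $S$, the category $\mathrm{MS}_S$ is compactly generated by the $X_+\{n\}$, and it is continuous in $S$. The inclusion $\mathbb A^1_+\to\mathbb P^1_+$ is homotopic to the constant map at $\infty$. For smooth projective $q$, the Gysin map of the diagonal gives an equivalence $q_\sharp\simeq q_*\Sigma^{\Omega_q}$, compatible with base change. Smooth projective schemes are dualizable, and $\mathrm{MGL}$ is *lisse*, that is, built by colimits from dualizable objects. Invariant objects are closed under limits and colimits.

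It follows that the tensor product of a lisse object $N$ with an invariant object is invariant. Hence
$$LN=N\otimes L\mathbb S,\qquad N\otimes C_S=\operatorname{cofib}(N\to LN).\tag{1}$$

**(I2)** [Ho1]. The Hopf map $\eta\colon\mathbb G\to\mathbb S$ and the classes $[u]\colon\mathbb S\to\mathbb G$ of units satisfy the Milnor–Witt relations. The swap on $\mathbb G^{\otimes2}$ is $-\langle-1\rangle=-1-\eta[-1]$.

**(I3)** [Bu, 2.1.3, 2.1.5, 3.1.1]. Let $g\colon Y\to S$ be a finite étale cover with $Y$ closed in $\mathbb G_{m,S}$. Then $g^*E=0$ implies $A\otimes E=0$. The minus part of $A[1/2]$ vanishes. For regular $S$, the spectrum $\mathbb S[P^{-1}]$ is invariant.

**(I4)** [BH]. Over any scheme, $L(\mathrm{MGL}/(a_1,a_2,\dots))=H\mathbb Z$. Thus $LM$ is mod $p$ motivic cohomology, denoted $H$. Over $k$, the $H$-module $L(H\otimes H)$ is a sum of copies of the $H\{m\}[s]$. The multiplicity of $H\{m\}[s]$ is the coefficient of $x^sw^m$ in $(1+x)\mathsf a$, where
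$$\mathsf a=\prod_{r\ge1}\frac{1+x^{p^r}w^{p^r-1}}{1-x^{p^r-1}w^{p^r-1}}.$$

**(I5)** Let $V$ be a field or a discrete valuation ring, and let $f\colon\operatorname{Spec}V\to\operatorname{Spec}\mathbb Z$. The pullback $f^*\mathbb Z(n)$, formed in Nisnevich sheaves, is Bloch's cycle complex on $\mathrm{Sm}_V$. In particular it is $\mathbb A^1$-invariant.

Indeed, on local rings the left Kan extension of $\mathbb Z(n)$ from smooth $\mathbb Z$-algebras is $\tau^{\le n}\mathbb Z(n)^{\rm mot}$ [Bo]. On smooth $V$-schemes, $\mathbb Z(n)^{\rm mot}$ is Bloch's complex [EM, BoK], whose cohomology sheaves vanish above degree $n$ [Ge].

**(I6)** [Mo, SS, Dr]. Over a field or a discrete valuation ring, all levels of $L\mathbb S$ are $(-1)$-connective.

**(I7)** [BK, GL, Mw]. Over $k$, the level $H_n$ is the sheaf $\nu^n$ of logarithmic $n$-forms, compatibly with products. This sheaf is Zariski locally generated by symbols, and $\nu^n(K)=K^M_n(K)/p$ for fields $K$.

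**(I8)** [Br, FLS, Bök]. Let $\mathcal F$ be the category of functors from finite-dimensional $k$-vector spaces to $k$-vector spaces, and let $I$ be the inclusion functor. Then $\mathrm{Ext}^s_{\mathcal F}(I,S^{p^r})$ is one-dimensional if $2p^r\mid s$, and zero otherwise. The Frobenius $I\to S^{p^r}$ is surjective on $\mathrm{Ext}^*_{\mathcal F}(I,-)$. Also $\mathrm{THH}_*(k)=k[\mu]$ with $|\mu|=2$.

### Three lemmas

Let $\mathrm{Tel}$ be the category of sequences $(E_n)$ of Nisnevich sheaves with elementary blowup excision, equipped with equivalences $E_n\simeq E_{n+1}^{\mathbb G}$. The group $\Sigma_m$ acts on $E_n\simeq\underline{\mathrm{Hom}}(\mathbb G^{\otimes m},E_{n+m})$ by permuting the copies of $\mathbb G$.

**Lemma 2.1.** *The functor $\mathrm{MS}_S\to\mathrm{Tel}$ is fully faithful. Its image consists of the sequences for which even permutations act trivially on all groups $\pi_*E_n(X)$. In particular, $E\simeq\operatorname{colim}_n\sigma(E_n)\{-n\}$.*

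*Proof.* The left adjoint $\mathrm{Tel}\to\mathrm{MS}_S$ is obtained by base change from the free stable presentably symmetric monoidal category on one object. In that universal case, it is pushforward of local systems of spectra along $\mathbb Z\times B\Sigma_\infty\to QS^0$.

By Barratt–Priddy–Quillen, this map is the plus construction, so its fibres have the homology of a point. Pullback of local systems is therefore fully faithful. Its image consists of the systems on whose homotopy groups the alternating group acts trivially. Base change preserves localizations, and locality is tested against the generators $X_+$. ∎

**Lemma 2.2.** *The levels of a $\sigma\mathcal O$-module are étale sheaves, and every $\sigma\mathcal O$-module is acyclic. If $E$ is acyclic, then $E\otimes\sigma(-)$ inverts étale-local equivalences.*

*Proof.* Let $g\colon Y\to X$ be a cover as in (I3), with $X\in\mathrm{Sm}_S$. In $\mathrm{MS}_X$, the cofibre of the augmentation of its Čech nerve is killed by $g^*$, hence by $A\otimes-$. So $\omega\underline{\mathrm{Hom}}(A,E')$ satisfies descent along $g$, for every $E'$.

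By the primitive element theorem, these covers and the Nisnevich covers generate the étale topology. Thus $\omega\underline{\mathrm{Hom}}(A,E')$ is an étale sheaf. By adjunction, $A\otimes\sigma(-)$ inverts étale-local equivalences, which gives the last assertion.

The unit of $\sigma\mathcal O$ factors through $A$, by the coordinate function. So a $\sigma\mathcal O$-module $E'$ is a retract of both $A\otimes E'$ and $\underline{\mathrm{Hom}}(A,E')$. ∎

**Lemma 2.3.** *For $f$ as in (I5), $M\otimes C_V\simeq f^*(M\otimes C_{\mathbb Z})$.*

*Proof.* By Lemma 2.1, $f^*H$ is the reflection into $\mathrm{MS}_V$ of the sequence
$$\Big(\operatorname{colim}_m\underline{\mathrm{Hom}}(\mathbb G^{\otimes m},f^*H_{n+m})\Big)_n.$$
These sheaves are $\mathbb A^1$-invariant by (I5), so the sequence already lies in $\mathrm{SH}(V)\subset\mathrm{MS}_V$. Thus $f^*H$ is invariant. The map $M\to f^*H$ has acyclic cofibre, so it is the $\mathbb A^1$-localization of $M$. Apply (1). ∎

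## 3. A t-structure on spectra supported in characteristic $p$

In §§3–4, $V$ is either $k$ or a discrete valuation ring of mixed characteristic $(0,p)$. Let $\varpi$ be a uniformizer, with $\varpi=0$ if $V=k$. Let $i\colon\operatorname{Spec}\kappa\to\operatorname{Spec}V$ be the closed point.

Let $\mathcal C\subset\mathrm{MS}_V$ be the ideal of spectra vanishing over $V[1/p]$. It is symmetric monoidal, with unit $\mathbf 1=\operatorname{cofib}(\operatorname{Spec}V[1/p]_+\to\mathbb S)$. The levels of its objects are supported on the special fibres $X_\kappa$, and codimensions are measured there.

**Proposition 3.1.** *Let $E\in\mathcal C$, and let $F=\pi_jE_n$ be a Nisnevich homotopy sheaf.*

*(a) On each $X\in\mathrm{Sm}_V$, the sheaf $F$ has a resolution whose $q$-th term is a sum of pushforwards from the codimension $q$ points of $X_\kappa$. In particular, sections of $F$ are detected at the generic points of $X_\kappa$.*

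*(b) The sequence $(\tau_{\ge0}E_n)_n$ is an object of $\mathcal C$.*

*Proof.* (a) Let $Y\subset X_\kappa$ be closed of codimension $>q$, and let $y\in Y$. Apply Gabber's presentation lemma [CTHK, HK] to $X_\kappa$ and lift the coordinates to $X$. After shrinking around $y$, we obtain an étale map $X\to\mathbb A^1_W$ which is a Nisnevich neighbourhood of $Y$. Here $W$ is smooth over $V$, and $Y$ is finite over $W$.

Let $T\subset W$ be the image of $Y$, and let $Y'\subset X$ be the preimage of $T$. Then $Y'$ has codimension $\ge q$. For $G=E_n$, the extension of supports $G_Y(X)\to G_{Y'}(X)$ factors through
$$G_Y(\mathbb P^1_W)\to G_{\mathbb P^1_T}(\mathbb P^1_W)\to G_{\mathbb A^1_T}(\mathbb A^1_W).$$
By (I1), the second map factors through restriction to $\infty$. Since $Y$ misses $\infty$, the composite is zero.

So the maps of the coniveau filtration vanish on homotopy sheaves. The associated Cousin complex is then the required resolution.

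(b) Pushforward from a point is exact in the Nisnevich topology, so these resolutions compute cohomology with supports. For $y\in X_\kappa$ of codimension $q$, let $\Gamma_y$ denote local cohomology at $y$. The $\Gamma_y$ jointly detect equivalences between sheaves supported on special fibres. By (a), $\Gamma_yF$ is concentrated in cohomological degree $q$. All descent spectral sequences below converge, by finite cohomological dimension.

*Bonding maps.* After localizing $X$ at $y$, the cohomology of $F$ on $\mathbb P^1_X$ with supports in $\mathbb P^1_y$ lies in degrees $q$ and $q+1$. The descent spectral sequence therefore degenerates, and a reduced class of degree $q$ lifts to a reduced class for $E_n$. By (I1) it dies on $\mathbb A^1$. Restriction to $\mathbb A^1$ is injective in degree $q$ by (a), so the class is zero.

Thus $\Gamma_y(F^{\mathbb G})$ is concentrated in degree $q$. The case $q=0$, together with (a), shows that $F^{\mathbb G}$ is coconnective. Hence the bonding map lifts uniquely to
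$$\tau_{\ge0}E_n\to(\tau_{\ge0}E_{n+1})^{\mathbb G}.$$
The functor $\Gamma_y$ identifies both sides with $\tau_{\ge-q}\Gamma_yE_n$, so this map is an equivalence.

*Blowups.* Let $\Delta F(X)$ be the total fibre of $F$ on the blowup square of the zero section of $\mathbb A^2_X$. By excision, $\Gamma_y\Delta F$ is built from three terms:

- cohomology supported at $(y,0)$, in degree $q+2$;
- cohomology of the blowup supported on the exceptional line over $y$, shifted into degrees $q+2$ and $q+3$;
- reduced cohomology of $\mathbb P^1_X$ supported on $\mathbb P^1_y$, shifted into degree $q+3$.

Only two adjacent degrees occur, so the spectral sequence converging to $\Gamma_y\Delta E_n=0$ degenerates. Thus $\Delta F=0$. It follows that $\tau_{\ge0}E_n$ has blowup excision in codimension $2$, for all smooth centres by the proof of [AHI23, 2.2].

Higher codimension follows by induction. Locally, a smooth centre $Y$ is a divisor in a smooth subscheme $Y'$. Blowing up $Y$ and then the strict transform of $Y'$ gives the same scheme as blowing up $Y'$ and then the preimage of $Y$, which has codimension $2$. The exceptional divisors over $Y'$ and over its strict transform are isomorphic. Comparing cofibres reduces excision for $Y$ to codimensions $2$ and $\operatorname{codim}Y'$.

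*Permutations.* The alternating groups act trivially on the homotopy sheaves of $\tau_{\ge0}E_n$. So they act unipotently on the homotopy groups of its sections. They are perfect for $m\ge5$, so they act trivially. Lemma 2.1 finishes the proof. ∎

Levelwise truncation therefore defines a t-structure on $\mathcal C$. Exactness in its heart is checked levelwise, and an infinitely connective object is zero. By the description of the coconnective objects, the connective part is generated by the $\mathbf 1\otimes X_+\{n\}$ for $n\in\mathbb Z$. In particular it is closed under tensor products.

## 4. Hodge homology detects acyclic spectra

Over $k$, consider the sheaves $\Omega^n$, $Z^n$ and $B^n$ of all, closed and exact forms. Multiplication by $d\log$ gives bonding maps. Hodge cohomology satisfies the projective bundle and blowup formulas. The Cartier isomorphism gives the same for $Z^n$ and $B^n$, by induction on $n$.

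We obtain commutative algebras $\Omega$ and $Z$ in the heart of $\mathrm{MS}_k$, and exact sequences
$$0\to B\to Z\xrightarrow{c}\Omega\to0,\qquad 0\to Z\xrightarrow{\iota}\Omega\xrightarrow{d}B\{1\}\to0,\tag{2}$$
$$0\to\nu\to Z\xrightarrow{\iota-c}\Omega\to Q\to0.\tag{3}$$
Here $c$ is the Cartier operator, the sequences (2) are $Z$-linear, and the levels of $Q$ vanish étale locally. By (I7), $\nu\simeq H$.

Let $\phi$ be the Frobenius of $\mathcal O$. It makes $Z$ a $\sigma\mathcal O$-algebra, for which $c$ is linear and $\iota$ is $\phi$-semilinear.

The pullback $\Omega_\kappa$ of $\Omega$ to $\kappa$ is given by absolute differential forms. Put $\bar\Omega=i_*\Omega_\kappa$, and define $\bar Z,\bar B,\bar\nu,\bar Q$ likewise. These lie in the heart of $\mathcal C$, where (2) and (3) remain exact.

**Lemma 4.1.** *For $E\in\mathrm{MS}_V$, the map $\bar\Omega\otimes E\to i_*(\Omega_\kappa\otimes i^*E)$ is an equivalence.*

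*Proof.* Both sides preserve colimits and twists. So we may take $E=X_+$, where $X$ is affine with an étale map $g\colon X\to\mathbb P^n_V$. Let $q$ be the structure map of $\mathbb P^n_V$, and use the same letters for base changes. We must show that
$$q_\sharp g_\sharp i_*\Omega_{X_\kappa}\to i_*q_\sharp g_\sharp\Omega_{X_\kappa}$$
is an equivalence. By (I1), $q_\sharp$ commutes with $i_*$.

Let $G$ be $\Omega_{X_\kappa}$ or $i_*\Omega_{X_\kappa}$. Its levels are $p$-torsion abelian étale sheaves. Let $g_!$ be the left adjoint of $g^*$ on étale sheaves. By proper base change, $g_!$ commutes on these sheaves with $\underline{\mathrm{Hom}}(Y_+,-)$ for smooth projective $Y$.

Hence the sequence $(g_!G_n)$ inherits the bonding equivalences and blowup excision, which can be tested on projective spaces. Even permutations act trivially on it. By Lemma 2.1 it is a motivic spectrum $g_!G$.

Both $g_!G$ and the $\sigma\mathcal O$-module $g_\sharp G$ have levels that are étale sheaves, by Lemma 2.2. They corepresent the same functor on spectra with such levels, so they agree. Finally, $g_!$ commutes with $i_*$, as one checks on stalks. ∎

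**Lemma 4.2.** *If $E\in\mathcal C$ is bounded below and $\bar\nu\otimes E=0$, then $E/(p,\eta)=0$.*

*Proof.* Let $F$ be the quotient of $\pi_0\mathbf 1$ by $p$ and $\eta$ in the heart. By (I2), the symbols in the graded ring $F_*$ are additive, anticommute, and satisfy the Steinberg relation.

Let $Y=\operatorname{Spec}V[t,(1-\varpi t)^{-1}]$, and let $\theta\colon Y_+\{-1\}\to F$ be the section $[1-\varpi t]$. Let $F'$ be the quotient of $F$ by the image of $\theta$.

*Step 1: $\theta^N=0$ for large $N$.* If $V=k$, then $\theta=0$. Otherwise, the Steinberg relations for $u$ and $(1-u)/(1-uv)$ give
$$[1-u][1-v]=[1-uv]\Big[\frac{u(1-v)}{(1-u)(1-uv)}\Big]\tag{4}$$
whenever $u$, $1-u$, $1-v$ and $1-uv$ are units.

Let $R$ be the henselization of $V[z,t_1,\dots,t_N]$ at the prime $(\varpi,z)$, and put $t=t_1\cdots t_N$. By Proposition 3.1(a), $F_*(R)\subset F_*(R[1/z])$. Induction using (4) and $[z]^2=[z][-1]$ gives
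$$\prod_j[1-zt_j]=[1-z^Nt]\,(\alpha+[z]\beta),\qquad\alpha,\beta\in F_*(R).$$
Now apply (4) with $u=z$ and $v=z^{N-1}t$. It shows that this product lies in the ideal of $F_*(R)$ generated by $[1-z^Nt]$ and $[1-z^{N-1}t]$.

Set $z=\varpi$. For large $N$, both units become $p$-th powers by Hensel's lemma. So $\theta^N=\prod_j[1-\varpi t_j]$ vanishes at the generic point of the special fibre of $Y^N$. By Proposition 3.1(a), it vanishes.

*Step 2: there is a surjection $\bar\nu\to F'$.* The sheaf $(\mathcal O^\times)^{\otimes n}$ maps to $F'_n$, and it surjects onto $\bar\nu_n$ by (I7). At a generic point of a special fibre, the kernel of this surjection is generated by multiples of $p$, Steinberg elements, and tensors with an entry in $1+\varpi\mathcal O$. All of these vanish in $F'_n$.

By Proposition 3.1(a), we get maps $\bar\nu_n\to F'_n$. They commute with multiplication by symbols, hence with the bonding maps. By Lemma 2.1 they define a map $\bar\nu\to F'$. It preserves the unit, so it is surjective.

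*Step 3.* Suppose $E/(p,\eta)\neq0$, and let $G$ be its lowest homotopy object. The elements $p$ and $\eta$ act nilpotently on $G$, so $\pi_0(G\otimes F)\ne0$. By Step 1, $\pi_0(G\otimes F')\neq0$. By Step 2, this object is a quotient of $\pi_0(G\otimes\bar\nu)=0$, a contradiction. ∎

**Theorem 4.3.** *Let $E\in\mathcal C$ be bounded below and acyclic. If $\Omega_\kappa\otimes i^*E=0$, then $E/(p,\eta)=0$.*

*Proof.* By Lemma 4.1, $\bar\Omega\otimes E=0$. The sequences (2) then give
$$\bar Z\otimes E\simeq\bar B\otimes E\simeq\bar Z\otimes E\{-1\}[1].$$
So $\bar Z\otimes E$ is infinitely connective, hence zero. By Lemmas 2.1 and 2.2, $\bar Q\otimes E=0$. Now (3) gives $\bar\nu\otimes E=0$, and Lemma 4.2 applies. ∎

## 5. The Hodge homology of motivic cohomology

In this section the base is $k$. The goal is to prove that $\Omega\otimes C_k=0$.

For an $\Omega$-module $N$, put $h_{s,m}(N)=[\mathbb G^{\otimes m}[s],N]$, and call $m$ the *weight*. Call $N$ *free* if it is a sum of modules $\Omega\{m\}[s]$. A free module has *finite type* if it is bounded below and has finitely many summands for each $s$.

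Since $h_{*,*}(\Omega)=k$, free modules are closed under colimits, fibres, retracts and tensor products. On them $h_{*,*}$ is conservative and satisfies the Künneth formula, and
$$h_{s,m}(N)^\vee=[N,\Omega\{m\}[s]]_\Omega.$$
Put $\chi(N)=\sum\dim h_{s,m}(N)\,x^sw^m$. Inequalities between series are coefficientwise.

If $X$ is smooth and projective, then $\Omega\otimes X_+$ is finite free. This follows from dualizability and the Künneth formula for Hodge cohomology.

### The additive group

Put $D=\Omega\otimes\sigma\mathcal O$. The Frobenius of $\mathcal O$ induces an $\Omega$-algebra endomorphism $\phi$ of $D$. Let $\epsilon_0\colon D\to\Omega$ be multiplication, and put $\epsilon_r=\epsilon_0\phi^r$. Let $J_n$ be the $D$-module $\operatorname{fib}(\phi^n\colon D\to D)$.

**Lemma 5.1.** *There are orthogonal idempotents $e_r\in h_{0,0}(D)$, for $r\ge0$, with the following properties.*

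1. *$\epsilon_r(e_r)=1$, $\phi(e_0)=0$ and $\phi(e_{r+1})=e_r$.*
2. *$D_r=e_rD$ is free. Moreover $D_0=\Omega\oplus\Omega\{1\}$, and $\pi_0D_r=\Omega$ for $r\geq1$.*
3. *$J_1=\bigoplus_re_rJ_1$.*

*Proof.* Let $\mathsf E$ be a supersingular elliptic curve over $k$. The Frobenius maps of $\mathsf E$ and $\mathbb G_a$ both have kernel $\alpha_p$. On $\mathrm{Sm}_k$ they are therefore injective, and their cokernels have the same étale sheafification. By Lemma 2.2, $J_1$ is the fibre of Frobenius on $\Omega\otimes\sigma\mathsf E$, where $\mathsf E$ is regarded as an abelian sheaf.

This sheaf is $\operatorname{colim}_n\Sigma^{\infty-n}K(\mathsf E,n)$, so in each range of degrees it is built from finitely many projective schemes $\mathsf E^j$. Thus $J_1$ is free of finite type. So is $J_n$, which is an iterated extension of copies of $J_1$.

Put
$$\mathcal E^{s,m}=[D,\Omega\{m\}[s]]_\Omega=\mathrm{Ext}^s(\mathcal O,\Omega^m),$$
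with Ext taken in sheaves of spectra. The simplicial affine spaces $K(\mathbb G_a,n)$ have linear structure maps. Computing with them shows that $\mathcal E$ satisfies the Künneth formula and is graded by the degree of homogeneous forms, where $\deg t=\deg dt=1$.

The degree one part of $\mathcal E$ has basis $t,dt$, in $s=0$. The group $\mathcal E^{0,*}$ consists of the additive forms on $\mathbb A^1$. It has basis $dt$ and the $t^{p^r}$, and $t^{p^r}$ is the functional $\epsilon_r$.

Multiplication on $\mathcal O$ gives a coproduct on $\mathcal E$. Restricted along $\mathbb A^1_+\to\mathcal O$, multiplication is the scaling action. So for a class $\alpha$ of degree $d$, the component of its coproduct in $\mathcal E^{0,0}\otimes\mathcal E$ is $t^d\otimes\alpha$. Hence only the degrees $p^r$ occur, and $e\in h_{0,0}(D)$ acts in degree $p^r$ by the scalar $\epsilon_r(e)$.

The functionals $\epsilon_0,\dots,\epsilon_r$ remain linearly independent on $J_{r+1}$, by the long exact sequence. So the ideal $\ker\phi^{r+1}\subset h_{0,0}(D)$ contains an element on which $\epsilon_j$ takes the value $\delta_{jr}$. This ideal is finite, so a power $e_r$ of that element is idempotent.

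If an idempotent $e$ is killed by $\phi^n$, then $eD=eJ_n$ is free, with dual $e\mathcal E$. Such idempotents are therefore determined by the values $\epsilon_j(e)$. This gives orthogonality and properties 1 and 2.

By the long exact sequence, every element of the dual of $J_1$ is fixed by a finite sum of the $e_r$. Since $J_1$ has finite type, property 3 follows. ∎

### Natural vector bundles

For a sheaf $G$ of $\mathcal O$-module spectra, put
$$\rho(G)=\Omega\otimes_{\sigma\mathcal O}\sigma G,\qquad t_j(G)=h_{j,0}(\rho G).$$
The functor $\rho$ is symmetric monoidal and preserves colimits and connectivity. Also
$$[\rho G,\Omega\{m\}[s]]_\Omega=\mathrm{Ext}^s_{\mathcal O}(G,\Omega^m).$$
So if $\rho G$ is free, its weights are nonnegative, and $t_*$ satisfies the Künneth formula on such $G$. Since $\epsilon_0(e_0)=1$ and $\phi(e_0)=0$,
$$\rho(\phi_*\mathcal O)=\Omega\otimes_{D,\phi}D=0.\tag{5}$$

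Put $D'=\rho(\mathcal O\otimes_k\mathcal O)=D\otimes_{\Omega\otimes\sigma k}\Omega$. The bar construction shows that $D'_r=e_rD'$ is free. Its weight zero part is dual to the degree $p^r$ part of $\mathrm{Ext}^*_k(\mathcal O,\mathcal O)$, by the scaling argument above.

Evaluating a projective resolution of $I\in\mathcal F$ on $\mathcal O$ identifies this part with $\mathrm{Ext}^*_{\mathcal F}(I,S^{p^r})$. For $r=0$, Lemma 5.1 identifies the weight zero ring with $k\otimes_{k\otimes k}k=\mathrm{THH}(k)$. By (I8), $\phi^r$ embeds $h_{*,0}(D'_r)$ in $k[\mu]$, and
$$h_{*,0}(D'_r)=k[\mu_r],\qquad\phi^r(\mu_r)=\mu^{p^r}.\tag{6}$$

Let $\mathrm{HH}=\mathcal O\otimes_{\mathcal O\otimes_k\mathcal O}\mathcal O$, and put $K_r=\phi^{r*}(\tau_{\ge1}\mathrm{HH})[-1]$. By Hochschild–Kostant–Rosenberg, $\pi_jK_r=\phi^{r*}\Omega^{j+1}$ for $j\ge0$. The module $\rho(\phi^{r*}\mathrm{HH})=\Omega\otimes_{D'_r}\Omega$ is free. Hence $\rho K_r$ is free, and by (6), $t_*(K_r)$ is one-dimensional, in degree $2p^r$.

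Let $\mathcal P_d$ be the category of finite length strict polynomial functors of degree $d$ over $k$. It is the category of finite modules over a Schur algebra. The object $S^d$ is injective, with $\mathrm{Hom}(P,S^d)=P(k)^\vee$.

Call a tensor product of Frobenius twists $T=I^{(r_1)}\otimes\dots\otimes I^{(r_n)}$ a *monomial*. Every simple functor is a quotient of a monomial. Indeed, an additive simple functor is some $I^{(r)}$. A nonadditive one of positive degree is a quotient of $P'\otimes P''$, for any simple subobject $P'\boxtimes P''$ of its cross effect, and we conclude by induction on the degree.

For a monomial $T$ of degree $d$, put $K_T=K_{r_1}\otimes\dots\otimes K_{r_n}$. Then:

- $\rho K_T$ is free, and $t_*(K_T)$ is one-dimensional, in degree $2d$;
- $\pi_0K_T=T(\Omega^1)$;
- each higher homotopy sheaf of $K_T$ has the form $P(\Omega^1)$ with $P(k)=0$.

**Lemma 5.2.** *For every $P\in\mathcal P_d$, the module $\rho(P(\Omega^1))$ is free.*

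*Proof.* Let $\delta(G)$ be the cofibre of the universal map from a free module to $\rho G$. That map is an isomorphism on $h_{*,*}$. The functor $\delta$ is exact and preserves connectivity.

Suppose that $\delta(P(\Omega^1))$ is $j$-connective for all $P$ of all degrees. This holds for $j=0$. Since $\delta(K_T)=0$, the object $\delta(T(\Omega^1))=\delta(\tau_{\ge1}K_T)[1]$ is $(j+1)$-connective for every monomial $T$.

If $P$ is a simple quotient of $T$, the hypothesis applied to the kernel shows that $\delta(P(\Omega^1))$ is $(j+1)$-connective. By extensions, the same holds for all $P$. So $\delta(P(\Omega^1))$ is infinitely connective, hence zero. ∎

Write $t_j(P)$ for $t_j(P(\Omega^1))$.

**Lemma 5.3.** *On $\mathcal P_d$, we have $t_j=0$ for $j\ne2d$, and $t_{2d}(P)\cong P(k)$ naturally. In particular,*
$$\mathrm{RHom}_{\mathcal O}(\Omega^1,\mathcal O)=k[-2],\qquad\mathrm{RHom}_{\mathcal O}(\Omega^n,\mathcal O)=0\quad(n\ge2).$$

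*Proof.* Induct on $j$, for all $d$ at once. The claim is clear for $j<0$. By induction, $t_{j-1}$ is exact, so $t_j$ is right exact. Also by induction, $t_{\le j}(\tau_{\ge1}K_T)=0$ for every monomial $T$. Hence
$$t_j(K_T)\cong t_j(T),\qquad t_{j+1}(K_T)\twoheadrightarrow t_{j+1}(T).\tag{7}$$
If $j\neq2d$, then $t_j$ vanishes on the monomials in $\mathcal P_d$, hence on all of $\mathcal P_d$.

Let $j=2d$, where we may assume $d>0$. For $n<d$, we have just seen that $t_{2d}$ vanishes on $\mathcal P_n$. So $t_{2d+1}$ is right exact there, and (7) gives
$$t_{2d+1}=0\quad\text{on }\mathcal P_n\text{ for }n<d.\tag{8}$$

We claim that for each monomial $T\in\mathcal P_d$, the canonical map $T\to S^d$ is nonzero on $t_{2d}$.

Let $\mathcal I_r\subset\mathcal O\otimes_k\mathcal O$ be the kernel of $u\otimes v\mapsto uv^{p^r}$. Put $\mathcal I=\mathcal I_0$, so that $\mathcal I_r=\phi^{r*}\mathcal I$. The class $\mu_r$ lies in the summand $t_{2p^r}(\mathcal I_r)$, and $1\otimes\phi^r$ maps $\mathcal I_r$ into $\mathcal I^{p^r}$. Multiplying these maps gives a commutative square
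$$\begin{array}{ccc}\mathcal I_{r_1}\otimes\dots\otimes\mathcal I_{r_n}&\longrightarrow&\mathcal I^d\\ \downarrow&&\downarrow\\ T(\Omega^1)&\longrightarrow&S^d\Omega^1=\mathcal I^d/\mathcal I^{d+1}.\end{array}$$
Let $z_T\in t_{2d}(S^d)$ be the image of $\mu_{r_1}\otimes\dots\otimes\mu_{r_n}$. By (6), $z_T$ maps to the class of $\mu^d$ under
$$t_{2d}(S^d)\to t_{2d}\big((\mathcal O\otimes_k\mathcal O)/\mathcal I^{d+1}\big).$$
This map is injective by (8). So $z_T$ does not depend on $T$.

Take $T=I^{\otimes d}$. The map $\mathcal I\to\mathcal I\otimes_{\mathcal O\otimes_k\mathcal O}\mathcal O=K_0$ sends $\mu$ to a generator of $t_2(K_0)$. By (7), the image of $\mu^{\otimes d}$ therefore spans $t_{2d}(I^{\otimes d})$. It is fixed by $\Sigma_d$, since $\mu$ has even degree. By right exactness it survives in $t_{2d}(S^d)$. This proves the claim.

The left exact functor $t_{2d}^\vee$ is represented by some $P_0\in\mathcal P_d$. A functional that is nonzero on $z_T$ gives a map $S^d\to P_0$. By the claim and (7), this map is bijective on $\mathrm{Hom}(T,-)$ for every monomial $T$, both sides being one-dimensional.

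Its kernel thus has no simple subobject, so it is zero. Since $S^d$ is injective, the map splits. The complement has no simple subobject either. So $P_0=S^d$. ∎

Put $\Omega'=\Omega\otimes_{\sigma\mathcal O}\Omega$ and $Z'=\Omega\otimes_{\sigma\mathcal O}Z$.

**Lemma 5.4.** *$\Omega'$ is free, and $\chi(\Omega')\le(1+x^2w^{-1})\,\mathsf a$.*

*Proof.* By Lemma 2.1, $\Omega'=\operatorname{colim}_n\rho(\Omega^n)\{-n\}$. It is free by Lemma 5.2, and it suffices to bound each term of the colimit.

We compute $\mathrm{RHom}_{\mathcal O}(\Omega^n,\Omega^m)$. On smooth algebras, $\mathcal O$ and $\Omega^n$ are left Kan extended from polynomial algebras. So we may work with functors on finitely generated polynomial $k$-algebras $R$.

Let $\Theta$ be a finite-dimensional nonnegatively graded commutative algebra with $\Theta_0=k$. Its Weil restriction $W_\Theta$ is defined by
$$\mathrm{Hom}(W_\Theta R,R')=\mathrm{Hom}(R,R'\otimes\Theta).$$
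Thus $W_\Theta(\mathrm{Sym}\,U)=\mathrm{Sym}(U\otimes\Theta^\vee)$, and $W_\Theta$ is a graded $\mathcal O$-algebra. For an $\mathcal O$-module $G$ with left Kan extension $\mathbf LG$, the unit $R\to W_\Theta R\otimes\Theta$ induces an equivalence
$$\mathrm{RHom}_{\mathcal O}\big(\mathbf LG(-\otimes\Theta)\otimes_\Theta k,\ \mathcal O\big)\simeq\mathrm{RHom}_{\mathcal O}(G,W_\Theta).$$
Indeed, on a generator $G=\mathcal O[\mathrm{Hom}(R,-)]$ both sides are $W_\Theta R$.

Put $\ell(\Theta)=\mathbb L_{\Theta/k}\otimes_\Theta k$. For $G=\Omega^n$, the first argument on the left is $\bigoplus_j\Omega^j\otimes\mathbf L\Lambda^{n-j}\ell(\Theta)$. The equivalence commutes with the scaling action of $\mathbb A^1$ on $\Theta$, so it respects the gradings. In weight $m$ we get, naturally in $\Theta$,
$$\mathrm{RHom}_{\mathcal O}(\Omega^n,W_{\Theta,m})\simeq\bigoplus_j\mathrm{RHom}_{\mathcal O}(\Omega^j,\mathcal O)\otimes\big(\mathbf L\Lambda^{n-j}\ell(\Theta)\big)_m^\vee.\tag{9}$$
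Both sides depend only on $\Theta/\Theta_{>m}$. So $\Theta$ need only be finite-dimensional in each weight.

Let $\Gamma$ be the divided power Hopf algebra on a generator of weight $1$, and let $\Theta^\bullet=\Gamma^{\otimes\bullet}$ be its cobar construction. The graded dual of $\Theta^\bullet$ is the bar construction of a polynomial ring in one variable. Its homotopy is $k$ in weight $0$ and $k[1]$ in weight $1$.

So the symmetric $\mathcal O$-algebra on $W_{\Theta^\bullet,1}\simeq\Omega^1[1]$ maps to $W_{\Theta^\bullet}$ by a weak equivalence. Therefore
$$|W_{\Theta^\bullet,m}|\simeq\mathbf LS^m(\Omega^1[1])\simeq\Omega^m[m].$$
This simplicial object is $m$-skeletal, so its realization commutes with $\mathrm{RHom}$.

We have $\Gamma=\bigotimes_{r\ge0}k[\gamma_r]/(\gamma_r^p)$, with $\gamma_r$ of weight $p^r$. Hence $\ell(\Gamma)=X\oplus Y[1]$, where $X$ has a basis of weights $1,p,p^2,\dots$ and $Y$ has a basis of weights $p,p^2,\dots$.

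The functor $\ell$ preserves coproducts, and cogroup structures in an additive $\infty$-category are unique. So $\ell(\Theta^\bullet)=\ell(\Gamma)\otimes\Theta_1^\bullet$, and $(\Theta_1^\bullet)^\vee$ realizes to $k[1]$. The décalage formulas $\mathbf L\Lambda^u(U[1])=\Gamma^u(U)[u]$ and $\mathbf LS^v(U[1])=\Lambda^v(U)[v]$ give
$$\big|(\mathbf L\Lambda^{e}\ell(\Theta^\bullet))_m^\vee\big|\simeq\bigoplus_{u+v=e}(S^uX\otimes\Lambda^vY)_m^\vee[u].$$
Realizing (9) and applying Lemma 5.3, we obtain
$$\mathrm{RHom}_{\mathcal O}(\Omega^n,\Omega^m)\simeq\bigoplus_{\substack{j+u+v=n\\ j\in\{0,1\}}}(S^uX\otimes\Lambda^vY)_m^\vee\,[u-m-2j].$$

Now read off $\chi(\rho(\Omega^n)\{-n\})$. A basis vector of $X$ of weight $p^r$ contributes $x^{p^r-1}w^{p^r-1}$, and one of $Y$ contributes $x^{p^r}w^{p^r-1}$. The choice $j=1$ contributes $x^2w^{-1}$. The exponent of the weight one vector is determined by $n$ and the other choices. The bound follows. ∎

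**Lemma 5.5.** *$Z'$ is free, the fibre of $c\colon Z'\to\Omega'$ is $Z'\{-1\}[1]$, and $\chi(\Omega')=(1+x^2w^{-1})\chi(Z')$.*

*Proof.* By (2) and (5), $\rho(B^{n+1})\simeq\rho(Z^n)[1]$. With the first sequence in (2), induction on $n$ shows that each $\rho(Z^n)$ is free. So $Z'$ is free. The same sequences give a cofibre sequence of $Z'$-modules
$$Z'\{-1\}[1]\to Z'\xrightarrow{c}\Omega'.$$
The first map is multiplication by the class coming from $\Omega[1]\simeq\rho(B^1)\to\rho(Z^1)$. It remains to show that this class is zero.

The connecting map $\rho(\Omega^1)\to\rho(B^1)[1]\simeq\Omega[2]$ is adjoint to the class of
$$0\to\mathcal O\to\phi_*\mathcal O\to Z^1\to\Omega^1\to0.$$
On a smooth $k$-scheme, this class is the obstruction to lifting to $\mathbb Z/p^2$ [DI, 3.5]. Raynaud's surfaces over finite fields do not lift ([Ra], [DI, 2.8]). So the connecting map is nonzero, hence a split surjection of free modules. Therefore $\rho(B^1)\to\rho(Z^1)$ is zero. ∎

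### The comparison

**Lemma 5.6.** *There is a cofibre sequence of $\Omega$-modules $Z'[1]\to\Omega\otimes\nu\to Z'$.*

*Proof.* Put $N=\Omega\otimes\Omega$. It is an algebra over $D=\Omega\otimes\sigma\mathcal O$, and $N\otimes_{D,\epsilon_0}\Omega=\Omega'$.

We first show that $e_0=1$ in $N$. By (5), $N\otimes_{D,\phi}D=0$. So $N=N\otimes_DJ_1=\bigoplus_re_rN$. For $r\ge1$, the map $\epsilon_r$ factors through $\phi$, so $e_rN\otimes_{D_r}\Omega=0$. Since $e_rN$ is connective and $\pi_0D_r=\Omega$, we get $e_rN=0$.

Write $\Omega\otimes Z=N_0\times N_1$, with $N_0=e_0(\Omega\otimes Z)$. The map $c$ kills $N_1$, because $e_0=1$ in $N$. The map $\iota$ kills $N_0$, because $\phi(e_0)=0$.

The augmentation ideal $\Omega\{1\}$ of $D_0$ has square zero, for weight reasons. Tensoring $\Omega\{1\}\to D_0\to\Omega$ over $D_0$ with $c\colon N_0\to N$ gives a map of cofibre sequences
$$\begin{array}{ccccc}Z'\{1\}&\to&N_0&\to&Z'\\ \downarrow&&\downarrow&&\downarrow\\ \Omega'\{1\}&\to&N&\to&\Omega'.\end{array}\tag{10}$$
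By Lemma 5.4, $h_{0,*}(\Omega')$ is spanned by $1$. So $h_{0,*}(D_0)\to h_{0,*}(N)$ is surjective.

Tensor (2) with $\Omega$ and apply $1-e_0$. This gives a cofibre sequence of $N_1$-modules
$$N_1\xrightarrow{\iota}N\to N_1\{1\}.$$
It splits, since $h_{-1,1}(N_1)=0$ by connectivity. So $N$ has a basis over $N_1$ consisting of $1$ and an element of $h_{0,1}(N)$, and this element comes from $D_0$. Hence $N_1\otimes_\Omega D_0\simeq N$.

It follows that $N_1\to N\to\Omega'$ is an equivalence. Therefore $\Omega'\{1\}\to N/N_1$ is an equivalence.

By Lemmas 2.1 and 2.2, $\Omega\otimes Q=0$. So (3) gives
$$\Omega\otimes\nu=\operatorname{fib}(N_0\oplus N_1\to N)=\operatorname{fib}(N_0\to N/N_1).$$
By (10), the last map restricts on $Z'\{1\}$ to $c\colon Z'\{1\}\to\Omega'\{1\}$, up to sign. The fibre of this restriction is $Z'[1]$, by Lemma 5.5. The top row of (10) now gives the required sequence. ∎

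**Theorem 5.7.** *$\Omega\otimes C_k=0$, and $\Omega\otimes H$ is free with series $(1+x)\mathsf a$.*

*Proof.* The ring $\Omega$ is an algebra over the invariant ring $\nu\simeq H$, hence over $L\mathbb S$. So $\Omega\otimes L\mathbb S=\Omega\oplus(\Omega\otimes C_k)$. Since $H=M\otimes L\mathbb S$,
$$\Omega\otimes H=(\Omega\otimes M)\oplus(\Omega\otimes M\otimes C_k).\tag{11}$$
As $M$ is lisse, $H\otimes M=L(H\otimes H)$. By (I4), $\Omega\otimes M=\Omega\otimes_H(H\otimes M)$ is free with series $(1+x)\mathsf a$.

Put $\mathsf b=\chi(Z')$. Lemmas 5.4–5.6 show that $\Omega\otimes H$ is free, and that
$$(1+x)\mathsf a\le\chi(\Omega\otimes H)\le(1+x)\mathsf b,\qquad(1+x^2w^{-1})\mathsf b\le(1+x^2w^{-1})\mathsf a.$$
If $\mathsf b\ne\mathsf a$, the coefficient of the lowest power of $x$ in $\mathsf b-\mathsf a$ would be both nonnegative and nonpositive. So $\mathsf b=\mathsf a$.

The second summand in (11) is therefore free with series zero, so it vanishes. Since $\Omega$ is a summand of $\Omega\otimes M$, we get $\Omega\otimes C_k=0$. ∎

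## 6. Proofs of the main results

*Proof of Theorem A.* First let $V$ be $k$ or a discrete valuation ring of mixed characteristic $(0,p)$. Put $C=C_V$, which is acyclic. By (I3), $C[1/p]=0$, and $C$ vanishes over $V[1/p]$. So $C\in\mathcal C$, and
$$C=\operatorname{cofib}(\mathbf 1\to\mathbf 1\otimes L\mathbb S).$$
By Lemma 2.1 and (I6), $C$ is bounded below.

By Lemma 2.3, both $i^*(M\otimes C)$ and the pullback of $M\otimes C_k$ to $\kappa$ are the pullback of $M\otimes C_{\mathbb Z}$. Theorem 5.7 therefore gives $\Omega_\kappa\otimes M\otimes i^*C=0$. As $\Omega$ is a summand of $\Omega\otimes M$, we get $\Omega_\kappa\otimes i^*C=0$.

Theorem 4.3 now gives $C/(p,\eta)=0$. Since $C[1/p]=0$, it follows that $C/\eta=0$. This is part 1 for $V$.

Suppose $p$ is odd. Then $2$ acts invertibly on $C$. The minus part of $C$ vanishes by (I3), because $C$ is acyclic. On the plus part $\eta$ acts as zero, because $\eta(1+\langle-1\rangle)=0$. But $\eta$ acts invertibly on $C$, so $C=0$.

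If $p=2$, then $C[1/2]=0$ by (I3). This proves parts 2 and 3 for $V$. Over $\mathbb Q$, the theorem is (I3).

By continuity and Zariski descent, invariance can be checked over the local rings of $S$. By continuity, it is also preserved by pullback to filtered colimits of smooth algebras. Fields and equicharacteristic discrete valuation rings are such colimits over their prime fields, by Popescu's theorem. The general case follows. ∎

*Proof of Corollary B.* Since $\mathrm{MGL}$ is oriented, $\eta$ acts on it as zero. So $\mathrm{MGL}$ is a summand of $\mathrm{MGL}\otimes\mathbb S/\eta$, which is invariant by Theorem A and (I1).

Over $\mathbb Z$, the spectrum $\mathrm{MGL}/(a_1,a_2,\dots)$ is then invariant, so it equals $H\mathbb Z$ by (I4). Pull back along $f$. ∎

## References

- [AHI23] T. Annala, M. Hoyois, R. Iwasa, *Algebraic cobordism and a Conner–Floyd isomorphism for algebraic K-theory*, J. Amer. Math. Soc. 38 (2025).
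- [AHI24] T. Annala, M. Hoyois, R. Iwasa, *Atiyah duality for motivic spectra*, arXiv:2403.01561.
- [AI] T. Annala, R. Iwasa, *Motivic spectra and universality of K-theory*, arXiv:2204.03434.
- [BH] T. Bachmann, M. J. Hopkins, *Motivic Eilenberg–Mac Lane spaces at the characteristic*, arXiv:2611.02320.
- [BK] S. Bloch, K. Kato, *p-adic étale cohomology*, Publ. Math. IHÉS 63 (1986).
- [BM] F. Binda, A. Merici, *Connectivity and purity for logarithmic motives*, J. Inst. Math. Jussieu 22 (2023).
- [Bo] T. Bouis, *Motivic cohomology of mixed characteristic schemes*, arXiv:2412.06635; *Weibel vanishing and the projective bundle formula for mixed characteristic motivic cohomology*, preprint (2025).
- [BoK] T. Bouis, A. Kundu, *Beilinson–Lichtenbaum phenomenon for motivic cohomology*, preprint (2025).
- [Bök] M. Bökstedt, *The topological Hochschild homology of $\mathbb Z$ and $\mathbb Z/p$*, preprint (1985).
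- [Br] L. Breen, *Extensions du groupe additif*, Publ. Math. IHÉS 48 (1978).
- [Bu] V. Burghardt, *Loyalty of the affine line in motivic homotopy theory*, arXiv:2610.11802.
- [Ch] X. Chen, *Logarithmic Suslin rigidity and comparisons of logarithmic motives*, arXiv:2611.39983.
- [CTHK] J.-L. Colliot-Thélène, R. Hoobler, B. Kahn, *The Bloch–Ogus–Gabber theorem*, Fields Inst. Commun. 16 (1997).
- [DI] P. Deligne, L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).
- [Dr] A. Druzhinin, *Stable $\mathbb A^1$-connectivity over a base*, J. reine angew. Math. 792 (2022).
- [EM] E. Elmanto, M. Morrow, *Motivic cohomology of equicharacteristic schemes*, arXiv:2309.08463.
- [FLS] V. Franjou, J. Lannes, L. Schwartz, *Autour de la cohomologie de Mac Lane des corps finis*, Invent. Math. 115 (1994).
- [Ge] T. Geisser, *Motivic cohomology over Dedekind rings*, Math. Z. 248 (2004).
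- [GL] T. Geisser, M. Levine, *The K-theory of fields in characteristic p*, Invent. Math. 139 (2000).
- [HK] A. Hogadi, G. Kulkarni, *Gabber's presentation lemma for finite fields*, J. reine angew. Math. 759 (2020).
- [Ho1] M. Hoyois, *Remarks on the motivic sphere without $\mathbb A^1$-invariance*, arXiv:2410.16757.
- [Ho2] M. Hoyois, *Homotopy invariance of the motivic sphere*, Oberwolfach Report 36/2025.
- [Ko] J. Kollár, *Resolution of singularities*, announcement and compilation of manuscripts, December 2026.
- [Log] *Motivic spectra are logarithmic*, arXiv:2612.15717.
- [Mo] F. Morel, *The stable $\mathbb A^1$-connectivity theorems*, K-Theory 35 (2005).
- [MRT] T. Moulinos, M. Robalo, B. Toën, *A universal Hochschild–Kostant–Rosenberg theorem*, Geom. Topol. 26 (2022).
- [Mw] M. Morrow, *K-theory and logarithmic Hodge–Witt sheaves of formal schemes in characteristic p*, Ann. Sci. ÉNS 52 (2019).
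- [Pa] D. Park, *On the log motivic stable homotopy groups*, Homology Homotopy Appl. 27 (2025).
- [Ra] M. Raynaud, *Contre-exemple au "vanishing theorem" en caractéristique $p>0$*, in *C. P. Ramanujam, a tribute* (1978).
- [SS] J. Schmidt, F. Strunk, *Stable $\mathbb A^1$-connectivity over Dedekind schemes*, Ann. K-Theory 3 (2018).
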